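# Paving over arbitrary MASAs: the conjectures of Popa and Popa–Vaes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Popa proved that ultraproducts of singular maximal abelian subalgebras (MASAs) of II₁ factors have the Kadison–Singer property, and conjectured that singularity is unnecessary. We prove this conjecture, with $\lceil 8\varepsilon^{-2}\rceil$ projections for self-adjoint elements. For one-sided paving we determine the optimal number of projections up to an additive constant 2. We also prove the Popa–Vaes paving conjecture, with the predicted order $\varepsilon^{-2}$, for every MASA in every von Neumann algebra.

## 1. Results

Let $A\subset M$ be a MASA. An *$r$-partition* is a family $p=(p_1,\dots,p_r)$ of projections in $A$ with sum 1. Put $E_p(x)=\sum_i p_ixp_i$.

The following notions are from [PV1]. An element $x$ is:

- *$(\varepsilon,n)$ pavable* if $\|E_p(x)-a\|\le\varepsilon\|x\|$ for some $n$-partition $p$ and some $a\in A$ with $\|a\|\le\|x\|$;
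- *$(\varepsilon,n)$ so-pavable* if every strong neighbourhood of 1 contains a projection $q\in M$ with $\|q(E_p(x)-a)q\|\le\varepsilon\|x\|$ for some such $p,a$;
- *$(\varepsilon,n;\kappa)$ app-pavable* if it is a strong limit of $(\varepsilon,n)$ pavable elements of norm at most $\kappa\|x\|$.

### Previously known results

- Popa [P, Theorem 0.1] proved paving for ultraproducts of **singular** MASAs. He conjectured it for arbitrary MASAs in finite factors [P, Conjecture 5.5.1].
- Popa and Vaes [PV2] improved the bound in the singular case to $\|E_p(x)\|\le 2\sqrt{r-1}/r$, for contractions with zero expectation. They showed that this is sharp.
- Marcus, Spielman and Srivastava [MSS] proved paving for matrices. Leake and Ravichandran [LR] improved the constants. Ravichandran and Srivastava [RS] paved $k$ Hermitian matrices simultaneously from above with $18k\varepsilon^{-2}$ blocks. Polynomial-time algorithms in finite dimensions appeared in 2026 [EJ, Ka, JSS].
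- Popa and Vaes [PV1, Conjecture 2.8] conjectured that all self-adjoint elements are so- and app-pavable over every MASA, with so-paving size $O(\varepsilon^{-2})$. They proved so-paving for type I algebras with separable predual, for Cartan subalgebras of amenable algebras and of profinite actions, and for some related examples.

To my knowledge both conjectures have remained open, even for general Cartan subalgebras of II₁ factors.

### New results

**Theorem A.** *Let $A_n\subset M_n$ be arbitrary MASAs in von Neumann algebras with faithful normal tracial states, and let $\mathbf A\subset\mathbf M$ be their ultraproduct. Let $x_1,\dots,x_k\in\mathbf M$ be self-adjoint contractions with $E_{\mathbf A}(x_j)=0$. For every $r$ there is an $r$-partition $p$ in $\mathbf A$ with*
$$E_p(x_j)\le 2\sqrt{k/r}\qquad(1\le j\le k).$$
*In particular, each such $x$ satisfies $\|E_p(x)\|\le\varepsilon$ for some partition of size $\lceil8\varepsilon^{-2}\rceil$, and every pure state of $\mathbf A$ has a unique state extension to $\mathbf M$.*

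**Theorem B.** *Let $A$ be any MASA in any von Neumann algebra $M$, and let $0<\varepsilon\le1$. Every self-adjoint $x\in M$ is $(\varepsilon,n)$ so-pavable and $(\varepsilon,n;4)$ app-pavable, with*
$$n\le 8\varepsilon^{-2}+5\varepsilon^{-1}+2 .$$

Theorem A proves Popa's conjecture. Theorem B proves both parts of the Popa–Vaes conjecture, with no assumption of separability, trace or normal expectation.

*Sharpness.* Let $v$ be the generator of order two in $L(\mathbb Z*\mathbb Z/2)$ and let $A=L(\mathbb Z)$. By [PV2, Proposition 4.3], every $r$-partition in $A^\omega$ with $r\ge2$ satisfies $\|E_p(v)\|\ge2\sqrt{r-1}/r\ge2/\sqrt{r+2}$. The automorphism that fixes $A$ and sends $v$ to $-v$ shows that $E_p(v)$ has symmetric spectrum. So for $\varepsilon<1$, the least $r$ that always achieves $E_p(x)\le\varepsilon$ satisfies
$$\lceil4\varepsilon^{-2}\rceil-2\le r\le\lceil4\varepsilon^{-2}\rceil .$$
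The two-sided size in Theorem A is asymptotically within a factor 2 of optimal. I do not settle whether the exact bound $2\sqrt{r-1}/r$ holds for all MASAs, as asked in [PV2].

Both theorems rest on the next statement. Write $\|x\|_\varphi=\varphi(x^*x)^{1/2}$, and write $x_+$ for the positive part of a self-adjoint $x$.

**Theorem C.** *Let $\varphi$ be a faithful normal state on $M$ whose centralizer contains the MASA $A$, and let $E:M\to A$ be the $\varphi$-preserving expectation. Let $c<\zeta$ and $0\le\sigma<\zeta$. Let $x_1,\dots,x_k\in M$ be self-adjoint, with $\|x_j\|\le c$ and*
$$E(x_j)\ge0,\qquad E\big((\zeta-x_j)^{-1}\big)\le(\zeta-\sigma)^{-1}.\tag{H}$$
*Put $z_0=\zeta/r+k\sigma$. Then the infimum over $r$-partitions $p$ of $\max_j\|(E_p(x_j)-z_0)_+\|_\varphi$ is zero.*

For matrices the infimum is attained. The parameters used for Theorem A then replace $18k\varepsilon^{-2}$ in [RS] by $\lceil4k\varepsilon^{-2}\rceil$.

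The main step is Section 3. It paves operators on bounded-degree graphs by a local random rule, with an error bound at each vertex, so neither amenability nor an invariant measure is needed. Sections 4 and 5 pass to general MASAs by freeness. Section 6 removes the expectation.

## 2. Mixed determinantal polynomials

The polynomials in this section are multivariate forms of those in [LR, RS]. Lemma 2.2(a) uses the barrier method of [MSS], and Lemma 2.2(b) strengthens the root comparison in [RS].

A real polynomial is *stable* if it has no zero with all variables in the open upper half-plane. Stability is preserved by differentiation, positive rescaling and identification of variables, real specialization, and limits, whenever the result is nonzero [W].

We use the following elementary fact.

**(PF)** A real rational function that is bounded at infinity and has imaginary part $\le0$ on the upper half-plane equals a constant plus $\sum h_\lambda/(x-\lambda)$, with $\lambda$ real and $h_\lambda\ge0$.

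This applies to $x\mapsto(\partial_yf/f)(x,y_0)$ when $f$ is stable, $y_0$ is real and $f(\cdot,y_0)\ne0$. Indeed, for $\operatorname{Im}x>0$ the roots of $f(x,\cdot)$ lie in the closed lower half-plane.

Let $V$ be finite. We consider stable polynomials $P$ in $z=(z_v)_{v\in V}$ and an auxiliary variable $\tau$. They are *monic*: if $n_v$ is the degree in $z_v$, then $\prod z_v^{n_v}$ has coefficient 1. All evaluations are at $\tau=0$. The symbol $\partial$ stands for $\partial_\tau$ or some $\partial_{z_v}$. Scalars are identified with constant vectors.

Say that $z\in\mathbb R^V$ is *above* $P$ if $P(z+s)\ne0$ for all scalars $s\ge0$. This is an open condition, since $s\mapsto P(z+s)$ is monic and real-rooted.

**Lemma 2.1.** *Fix $u\in V$. Write $P=P_0\prod_{l=1}^n(z_u-\lambda_l)$, where $P_0$ is the leading coefficient in $z_u$.*

*(a) At real points with $P_0\neq0$ the $\lambda_l$ are real, and for $\partial\neq\partial_{z_u}$,*
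$$\partial\log P=\partial\log P_0+\sum_l\frac{h_l}{z_u-\lambda_l},\qquad h_l\ge0,\qquad\sum_l h_l=-\partial\sum_l\lambda_l .$$

*(b) If $z$ is above $P$ and $z'\ge z$, then $z'$ is above $P$ and $0\le\partial\log P(z')\le\partial\log P(z)$.*

*(c) Above $P_0$, both $\max\lambda_l$ and $\min\lambda_l$ are nonincreasing in each $z_v$. A point $z$ is above $P$ if and only if it is above $P_0$ and $z_u>\max\lambda_l$.*

*Proof.* For (a), apply (PF) and compare coefficients of $1/z_u$.

Next apply (PF) to $s\mapsto\partial\log P(z+s)$, which vanishes at infinity. This gives $\partial P\ge0$ above $P$. Along the segment from $z$ to $z'$, each $P(\cdot+s)$ with $s\ge0$ is therefore nondecreasing as long as we stay above $P$. So there is no first exit point, and $z'$ is above $P$.

By (a), $|P/P_0|$ is nondecreasing in the other variables while $z_u>\max\lambda_l$, and nonincreasing while $z_u<\min\lambda_l$. Hence, above $P_0$, the first condition persists when those variables increase, and the second persists when they decrease. This gives the monotonicity and the "if" part of (c).

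Conversely, if $z$ is above $P$, then so is $z-\epsilon$ for some $\epsilon>0$. Thus $P_0=\lim_{z_u\to\infty}P/z_u^n$ is nonnegative and nondecreasing on $\{z'\ge z-\epsilon\}$. A zero at some $z'\ge z$ would force $P_0$ to vanish on a box. So $z$ is above $P_0$, and no root $\lambda_l$ is $\ge z_u$.

The last inequality in (b) follows from (a) and (c), one coordinate at a time. ∎

### Construction of the polynomials

Let $X_1,\dots,X_k$ be Hermitian matrices on $\ell^2(V)$ with nonnegative diagonal and norm at most $c$. Write $X[U]$ for a principal submatrix. For matrices, (H) refers to the expectation onto the diagonal. It passes to principal submatrices, because $(T[U])^{-1}\le T^{-1}[U]$ for positive invertible $T$.

Fix a vector $\xi$ and a pair $(i_0,j_0)\in[r]\times[k]$. For $\alpha=(i,j)$ put $X_\alpha=X_j$, except that $X_{(i_0,j_0)}=X_{j_0}-\tau\xi\xi^*$. Start from the stable polynomial
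$$\prod_{\alpha}\det\big(\operatorname{diag}(z_{v,\alpha})_{v}-X_\alpha\big).$$
At each vertex $v$ apply one of two linear operations.

- *Identification over $C\subset[r]$.* Differentiate once in each $z_{v,\alpha}$ with $\alpha\notin C\times[k]$, and set the remaining $z_{v,\alpha}$ equal to $z_v$.
- *Contraction with a probability vector $\pi_v$ on $[r]$.* Send $\prod_\alpha z_{v,\alpha}$ to $z_v$, send $\prod_{\alpha\ne(i,j)}z_{v,\alpha}$ to $\pi_v(i)$, and send lower monomials in these variables to 0.

The result is monic and stable. Indeed, if all $\pi_v(i)>0$, then up to a positive factor contraction amounts to substituting $z_{v,(i,j)}=z_v/(kr\pi_v(i))$ and differentiating $kr-1$ times. The general case is a limit.

If $\pi_v$ is uniform on $C$, the two operations at $v$ give, respectively,
$$P_0\prod_{l=1}^{k|C|}(z_v-\lambda_l)\qquad\text{and}\qquad P_0\Big(z_v-\frac1{|C|}\sum_l\lambda_l\Big).\tag{2.1}$$
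Above $P_0$ all $\lambda_l$ are nonnegative. This follows from Lemma 2.1(c), since the $\lambda_l$ tend to diagonal entries $X_j(v,v)$ as the other variables tend to $+\infty$.

Let $Q_V$ be the result of contracting at every vertex. Explicitly,
$$Q_V(z)=\mathbb E\prod_\alpha\det\big((\operatorname{diag}z-kX_\alpha)[V_\alpha]\big),\tag{2.2}$$
where each $v$ is placed independently in $V_{(i,j)}$ with probability $\pi_v(i)/k$. For $U\subset V$ define $Q_U$ using principal submatrices. By Lemma 2.1, a point above $Q_V$ is above $Q_U$, and at such a point $\partial_\tau\log Q_U\le\partial_\tau\log Q_V$.

**Lemma 2.2.** *(a) Assume (H), and let every $\pi_v$ be uniform on $[r]$. Then $z_0$ is above $Q_V$, and at $z_0$*
$$\partial_{z_v}\log Q_V\le r/\zeta,\qquad\partial_\tau\log Q_V\le\langle(\zeta-X_{j_0})^{-1}\xi,\xi\rangle .$$

*(b) Let every $\pi_v$ be a point mass, with colour classes $V_i$. If the scalar $z$ is above $Q_V$, then $X_j[V_i]<z$ for all $i,j$. Moreover, with $\xi'=\xi|_{V_{i_0}}$,*
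$$\langle(z-X_{j_0}[V_{i_0}])^{-1}\xi',\xi'\rangle\le\partial_\tau\log Q_V(z).$$

*Proof.* (a) Start with identification over $[r]$ at all vertices. The point $\zeta$ is above this polynomial. There each $\partial_{z_v}\log P\le kr/(\zeta-\sigma)$, and $\partial_\tau\log P$ equals the stated bound.

Switch the vertices to contraction one at a time, moving the switched coordinate from $\zeta$ to $z_0$. Suppose the bounds still hold when we reach $v$. In (2.1) we have $0\le\lambda_l<\zeta$ and $\sum_l(\zeta-\lambda_l)^{-1}\le kr/(\zeta-\sigma)$. Convexity gives $\sum\lambda_l\le kr\sigma$, so $z_0-r^{-1}\sum\lambda_l\ge\zeta/r$.

Thus the new point is above the new polynomial, whose logarithmic derivative in $z_v$ is at most $r/\zeta$. No other logarithmic derivative increases, since
$$\frac{r^{-1}\sum h_l}{z_0-r^{-1}\sum\lambda_l}\le\frac{\sum h_l}{\zeta}\le\sum_l\frac{h_l}{\zeta-\lambda_l}.$$

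(b) Switch in the opposite direction, with $|C|=1$, keeping the point fixed. At each step $z>\sum\lambda_l\ge\max\lambda_l$, and
$$\sum_l \frac{h_l}{z-\lambda_l}\le\frac{\sum h_l}{z-\sum\lambda_l}.$$
So $z$ stays above the polynomial and $\partial_\tau\log P$ does not increase. We end at $\prod_{i,j}\det\big((\operatorname{diag}z-X_{(i,j)})[V_i]\big)$, which gives both claims. ∎

### Dependence on one vertex

Fix $u\in V$. Since $Q_V$ is affine in $\pi_u$,
$$Q_V=Q_{V\setminus u}\cdot\Big(z_u-\sum_i\pi_u(i)\,\Sigma_i^V\Big),$$
where the rational functions $\Sigma_i^V$ depend on neither $z_u$ nor $\pi_u$. Put
$$a_i^V(z)=-\tfrac{d}{ds}\Sigma_i^V(z+s)\big|_{s=0}.$$

We say that the $X_j$ *live on* a graph if their entries vanish between distinct nonadjacent vertices. Balls in the graph are denoted $B_R(u)$.

**Lemma 2.3.** *Let $z$ be above $Q_{V\setminus u}$, with $\max_v z_v+kc\le\Lambda$.*

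*(a) If $u\in U\subset V$ and $z'\ge z$ on $U$, then $0\le\Sigma_i^U(z')\le\Sigma_i^V(z)$.*

*(b) We have*
$$\Sigma_i^V(z+s)=\sum_jX_j(u,u)+\int\frac{d\rho_i^V(t)}{t+s}.$$
*Here $\rho_i^V\ge0$ is supported on the roots of $t\mapsto Q_{V\setminus u}(z-t)$, and these roots lie in $(0,\Lambda]$. In particular $\Sigma_i^V$ is convex along constant directions above $Q_{V\setminus u}$.*

*(c) Suppose the $X_j$ live on a graph containing $V$, that $R$ is even, and that $z-\eta$ is above $Q_{V\setminus u}$, where $0<\eta<\Lambda$. Let $U=V\cap B_R(u)$. Then $\Sigma_i^V(z)$ and $\Sigma_i^U(z)$ agree up to a factor $(1+4\Lambda/(R^2\eta))^2$, and so do $a_i^V(z)$ and $a_i^U(z)$.*

*Proof.* Take $\pi_u$ to be the point mass at $i$.

(a) Use Lemma 2.1(c). Deleting $v$ is the limit $z_v\to\infty$, and $\Sigma_i^{\{u\}}=\sum_jX_j(u,u)\ge0$.

(b) By stability, $\operatorname{Im}\Sigma_i^V(z+s)\le0$ when $\operatorname{Im}s>0$, so (PF) applies. For $t>\Lambda$ all the matrices in (2.2) are negative definite at $z-t$. Hence there is no root $t>\Lambda$.

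(c) Put $y_v=1/z_v$. Then $\widetilde Q_V=Q_V\prod y_v$ is a polynomial in $y$ with constant term 1. Setting $y_v=0$ deletes $v$, and $\widetilde Q$ is multiplicative over connected components. So every monomial of the power series $\log\widetilde Q_V$ has connected support.

The coefficient of $y_u$ in this series is $-\Sigma_i^V$. Therefore the terms of $\Sigma_i^V$ of degree at most $R$ involve only $U$, and
$$\Sigma_i^V(z+s)-\Sigma_i^U(z+s)=O(s^{-R-1})\qquad(s\to\infty).$$
So $\rho_i^V$ and $\rho_i^U$ have the same moments of order less than $R$. Both are supported in $[\eta,\Lambda]$.

Let $n=R/2$, and let $T_n$ be the Chebyshev polynomial. Define a polynomial $q$ of degree $n-1$ by
$$1-tq(t)=T_n\Big(\frac{\Lambda+\eta-2t}{\Lambda-\eta}\Big)\Big/\,T_n\Big(\frac{\Lambda+\eta}{\Lambda-\eta}\Big).$$
Since $T_n(1+x)\ge1+n^2x$ for $x\ge0$, we have $|1-tq(t)|\le\epsilon:=(1+2n^2\eta/\Lambda)^{-1}$ on $[\eta,\Lambda]$. The two measures give the same integrals to $q$ and to $q^2$. Compare these with the integrals of $1/t$ and $1/t^2$, and use $(1+\epsilon)/(1-\epsilon)=1+4\Lambda/(R^2\eta)$. ∎

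To control the distance to the roots, fix $\theta>0$. For $z$ above $Q_V$ put
$$F_V(z)=\sum_t\big(e^{\theta/t}-1\big),$$
summed with multiplicity over the roots of $t\mapsto Q_V(z-t)$.

**Lemma 2.4.** *There are $h_i\ge0$, independent of $z_u$ and $\pi_u$, with the following property. Let $h$, $a$ and $D$ be the $\pi_u$-averages of $h_i$, $a_i^V$ and $z_u-\Sigma_i^V$. Then*
$$\frac hD\le F_V-F_{V\setminus u}\le e^{\theta(1+a)/D}\,\frac hD,\qquad\partial_{z_u}F_V\le-\frac h{D^2}.$$

*Proof.* Let $\nu_i$ be the point mass at 0 plus the image of $t^{-2}d\rho_i^V(t)$ under $t\mapsto1/t$. Put $\nu=\sum\pi_u(i)\nu_i$, which has mass $1+a$. By Lemma 2.3(b),
$$\frac{Q_V(z-s)}{Q_{V\setminus u}(z-s)}=D-f(s),\qquad f(s)=\sum_{m\ge1}s^m\int\mu^{m-1}d\nu(\mu).$$
Let $\mathcal L$ act termwise on power series by $\mathcal L(s^m)=\theta^m/(m-1)!$. Then $\mathcal L(-\log(1-s/t))=e^{\theta/t}-1$, so
$$F_V-F_{V\setminus u}=\sum_{n\ge1}\frac{\mathcal L(f^n)}{nD^n}.$$
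Put $h_i=\theta\int e^{\theta\mu}d\nu_i$, so that $\mathcal L(f)=h$. All $\mathcal L(f^n)$ are nonnegative and independent of $z_u$. This gives the lower bound and the derivative bound.

By Hölder's inequality, the coefficient of $s^m$ in $f^n$ is at most $\binom{m-1}{n-1}(1+a)^{n-1}\int\mu^{m-n}d\nu$. Hence $\mathcal L(f^n)\le h\,(\theta(1+a))^{n-1}/(n-1)!$, which gives the upper bound. ∎

## 3. A local colouring rule

A *colouring rule* assigns a colour in $[r]$ to each vertex $v$ of a graph. The colour is a Borel function of the isomorphism class of the graph rooted at $v$, decorated with the principal minors of the $X_j$ and with independent uniform labels at the vertices. Let $p_i$ be the random diagonal projection onto the vertices of colour $i$.

**Theorem 3.1.** *Fix $r,k,c,\zeta,\sigma$ as in Theorem C, integers $d,\ell$, and numbers $z_1>z_0$ and $\delta>0$. Let $g\ge0$ be continuous on $\mathbb R$, with $g(\lambda)\le(z_1-\lambda)^{-1}$ for $\lambda<z_1$. There is a colouring rule with the following property.*

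*Let $X_1,\dots,X_k$ be self-adjoint operators of norm at most $c$ that satisfy (H) and live on a countable graph of degree at most $d$. Then for all $i,j$ and every unit vector $\xi$ supported in a ball of radius $\ell$,*
$$\mathbb E\,\langle p_i\,g(p_iX_jp_i)\,p_i\xi,\xi\rangle\le\langle(\zeta-X_j)^{-1}\xi,\xi\rangle+\delta .$$

*Proof.* By scaling we may assume $z_1=1$. Choose a polynomial $g_0$ within $\delta/3$ of $g$ on $[-c,c]$, and put $\ell'=\ell+\deg g_0$.

**Parameters.** We choose the following, in this order and independently of the graph:

1. a large $L\ge4$;
2. $\kappa>0$ with $z_0+2\kappa+3\kappa L\le1$;
3. a large $K\ge2$;
4. $\Lambda=1+e^{2KL}+kc$, and $\theta>0$ with $e^{8K\theta/\kappa}\le1+\kappa/\Lambda$;
5. a large even $R\ge\ell'$.

Put $\eta=R^{-3/2}$ and $J=\lceil R^{1/4}\rceil$. For large $R$,
$$J\ge2,\qquad K\eta\le\kappa,\qquad 2^{2-J}e^{2KL}\le\eta/4,\qquad\big(1+4\Lambda/(R^2\eta)\big)^2\le1+\kappa\le2 .$$

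**The rule.** Time runs over $[0,L]$. Put $z=z(t)=z_0+\kappa+3\kappa t$. Initially all vertices are uncoloured. Let $\pi_v$ be uniform while $v$ is uncoloured, and the point mass at its colour afterwards.

For an uncoloured vertex $u$, let $\hat\Sigma_i$ and $\hat a_i$ be the quantities $\Sigma_i$ and $a_i$ at $u$, computed in $B_R(u)$ at the constant vector $z$. Call $u$ *good* if $z$ is above $Q_{B_R(u)\setminus u}$ and $1+\hat a_i\le K$ for all $i$. A good vertex takes colour $i$ at rate
$$\beta_i=\tfrac1r\,(z-\hat\Sigma_i-2\kappa)_+ .$$
Other vertices do not change. Vertices still uncoloured at the end receive colour 1.

The total rate $\beta=\sum\beta_i$ is at most 1. We realize the process by Harris's graphical construction, letting each label encode a rate-one Poisson clock with uniform marks. Consider chains of $n$ rings that start at a given vertex, have decreasing times and take steps of length at most $R$. Their expected number is at most $((d+1)^RL)^n/n!$. So almost surely each decision depends on finitely many earlier ones, and we have a colouring rule.

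**A finite comparison system.** Fix $i_0,j_0$ and a unit vector $\xi$ supported in $B_\ell(o)$. The following objects are used only in the analysis. Put $W=B_{\ell'}(o)$ and $B=B_{JR}(o)$. For $u\in B$ put
$$m(u)=\lceil\operatorname{dist}(o,u)/R\rceil,\qquad\phi_u=2^{m(u)-J}e^{2Kt},\qquad w_u=z+\phi_u .$$
Then $\dot w_u=3\kappa+2K\phi_u$, and $\phi_u/2\le\phi_v\le2\phi_u$ for $v\in B\cap B_R(u)$.

Let $T$ be the first time at which $w-\eta$ is not above $Q_B$, with $T=\infty$ if this never happens. By Lemma 2.2(a) it does not happen at time 0. Since $w$ increases, it can happen only at a jump.

Consider a state in which $w-\eta$ is above $Q_B$. For $u\in B$ write $\Sigma_i=\Sigma_i^B(w)$, $a_i=a_i^B(w)$ and $D_i=w_u-\Sigma_i$. Let $D$ be the $\pi_u$-average of the $D_i$, so that $0<D\le w_u$.

**Step 1: local estimates.** We claim:

(i) If $u$ is good and $\beta_i>0$, then $D_i\ge r\beta_i+\phi_u+\kappa$ and $1+a_i\le8K$.

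(ii) If $u$ is good, then $D-\beta\le2K\phi_u+2\kappa$.

(iii) If $u\in W$ is uncoloured and not good, then $1+a_i\ge K/8$ for some $i$.

Let $U=B\cap B_R(u)$. We use Lemma 2.3 throughout.

Suppose $u$ is good and $m(u)<J$. Then $U=B_R(u)$ and $w\le z+2\phi_u$ on $U$. Monotonicity and convexity give, for all $i$,
$$\hat\Sigma_i-\Sigma_i^U(w)\le2(K-1)\phi_u.\tag{3.1}$$
Since $\Sigma_i\ge\Sigma_i^U(w)$, we get $D_i\le r\beta_i+2\kappa+2K\phi_u$, and (ii) follows. If instead $m(u)=J$, then $\phi_u\ge1$, and (ii) follows from $D\le w_u\le2\phi_u$.

Now suppose $\beta_i>0$. Then $\hat\Sigma_i\le1$, so (3.1) also holds when $m(u)=J$. Moreover $\Sigma_i\le(1+\kappa)\Sigma_i^U(w)\le\hat\Sigma_i+\kappa$, which is the first part of (i). Since $w-\phi_u/2\ge z$ on $U$, convexity and (3.1) give
$$\tfrac12\phi_u\,a_i^U(w)\le\Sigma_i^U(w-\phi_u/2)-\Sigma_i^U(w)\le2(K-1)\phi_u .$$
Thus $a_i\le2a_i^U(w)\le8(K-1)$, which completes (i).

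Finally let $u\in W$. Then $U=B_R(u)$ and $w-\eta/4\le z\le w$ on $U$. So $z-\eta/4$ is above $Q_{U\setminus u}$, and
$$\tfrac\eta4\,\hat a_i\le\Sigma_i^U(z-\eta/4)-\Sigma_i^U(z)\le\Sigma_i^U(w-\eta/2)-\Sigma_i^U(w)\le\eta\,a_i^U(w)\le2\eta\,a_i .$$
The third inequality uses $(t-\eta/2)^{-1}-t^{-1}\le\eta/t^2$ for $t\ge\eta$. Hence $\hat a_i\le8a_i$, which proves (iii).

By (i) and Lemma 2.1(c), $w$ remains above $Q_B$ after every jump up to and including $T$.

**Step 2: supermartingales.** Let $\Psi$ be one of $F_B$, $\partial_\tau\log Q_B$ or $\partial_{z_v}\log Q_B$, evaluated at $w(t)$. We claim that $\Psi$, stopped at $T$, is a nonnegative supermartingale.

Fix $u\in B$. A logarithmic derivative has the form $\Psi=\Psi_0+h/D$, where $h=\sum\pi_u(i)h_i$, and $\Psi_0$ and the $h_i\ge0$ do not depend on $w_u$ or $\pi_u$. Indeed $h_i=-\partial\Sigma_i$ by Lemma 2.1(a), or $h_i=1$ when $\partial=\partial_{z_u}$. For $F_B$ we use Lemma 2.4 instead. Put $\epsilon=0$ for logarithmic derivatives and $\epsilon=\kappa/\Lambda$ for $F_B$.

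The motion of $w_u$ contributes at most $-(3\kappa+2K\phi_u)h/D^2$ to the drift of $\Psi$.

Jumps at $u$ occur only if $u$ is good. Put $q=z/w_u\le1$, so that $qD\le1$. If $\beta_i>0$, then (i) and $r\beta_i\le z$ give $r\beta_i/D_i\le q$. Also $e^{\theta(1+a_i)/D_i}\le1+\kappa/\Lambda$ by (i). Using (ii), the jumps at $u$ contribute at most
$$(1+\epsilon)\sum_{\beta_i>0}\frac{\beta_ih_i}{D_i}-\frac{\beta h}D\le\frac h{D^2}\,qD\,(D-\beta+\epsilon D)\le\frac h{D^2}\,(2K\phi_u+2\kappa+\epsilon\Lambda).$$

So the total drift is nonpositive. The stopped process and its jump rates are bounded, and the claim follows.

For a logarithmic derivative we have shown more: the drift is at most $\kappa\sum_u\partial_{z_u}\Psi$. Take $v\in W$ uncoloured and $\Psi=\partial_{z_v}\log Q_B=1/D$, where $D$ and $a_i$ now refer to $v$. The bound then equals $-\kappa D^{-2}r^{-1}\sum_i(1+a_i)$. We have $D\le w_v\le1$. So by (iii), the drift is at most $-\kappa K/(8r)$ whenever $v$ is uncoloured and not good.

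**Step 3: the process succeeds on $W$.** Initially $w-\kappa$ is above $Q_B$, so $F_B\le|B|e^{\theta/\kappa}$. At time $T$ we have $F_B\ge e^{\theta/\eta}-1$. Hence
$$\mathbb P(T\le L)\le\frac{|B|\,e^{\theta/\kappa}}{e^{\theta/\eta}-1}.$$
This tends to 0 as $R\to\infty$, because $\log|B|=O(R^{5/4})$ while $\theta/\eta=\theta R^{3/2}$.

Fix $v\in W$. Its supermartingale $1/D$ starts at a value at most $r/\zeta$. Split the time before $\min(T,L)$ during which $v$ is uncoloured into three parts.

- The expected time during which $v$ is not good is at most $8r^2/(\zeta\kappa K)$, by Step 2.
- The expected time with $D\le L^{-1/2}$ is at most $r\sqrt L/\zeta$, by Markov's inequality.
- At the remaining times, (ii) gives $\beta\ge L^{-1/2}-3\kappa\ge\frac12L^{-1/2}$. Since $v$ jumps at most once, this part has expected length at most $2\sqrt L$.

Therefore
$$\mathbb P(T=\infty\text{ and }v\text{ is uncoloured at time }L)\le\frac{2+r/\zeta}{\sqrt L}+\frac{8r^2}{\zeta\kappa KL}.$$
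Let $\mathcal E$ be the event that $T=\infty$ and the process colours all of $W$. We have $|W|\le(d+1)^{\ell'}$. Choosing $L$, then $K$, then $R$ large, we obtain $\mathbb P(\mathcal E^c)\max_{[-c,c]}g\le\delta/3$.

**Step 4: conclusion.** Let $W'$ be the set of vertices of $W$ with colour $i_0$, and let $\xi'=\xi|_{W'}$. Comparing $g$ with $g_0$ gives
$$\langle p_{i_0}g(p_{i_0}X_{j_0}p_{i_0})p_{i_0}\xi,\xi\rangle\le\langle g(X_{j_0}[W'])\xi',\xi'\rangle+2\delta/3 .$$
We have $w(L)\le1$ on $W$. So on $\mathcal E$, Lemma 2.2(b) gives
$$\langle g(X_{j_0}[W'])\xi',\xi'\rangle\le\partial_\tau\log Q_W(1)\le\partial_\tau\log Q_B(w(L)).$$
By Step 2 and Lemma 2.2(a), the integral of the right side over $\mathcal E$ is at most $\langle(\zeta-X_{j_0})^{-1}\xi,\xi\rangle$. ∎

## 4. Random partitions are asymptotically free over the normalizer

Let $A\subset M$, $\varphi$ and $E$ be as in Theorem C. On bounded sets, $\|\cdot\|_\varphi$ induces the strong topology. We record two facts.

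**(F1)** As the partition $p$ is refined, $\|E_p(x)-E(x)\|_\varphi\to0$.

Indeed, the $E_p$ are decreasing orthogonal projections on $L^2(M,\varphi)$. The strong limit of $E_p(x)$ lies in $A'\cap M=A$, so it equals $E(x)$. The same holds along any refining sequence of partitions that generates $A$.

**(F2)** Fix $x_0,\dots,x_m\in M$, and let $Y=x_0a_1x_1\cdots a_mx_m$ with contractions $a_l\in A$. If $b$ stays bounded and $\|b\|_\varphi\to0$, then $\|bY\|_\varphi\to0$ uniformly in the $a_l$.

This follows by induction from $\|ba\|_\varphi\le\|b\|_\varphi\|a\|$ for $a\in A$, and from strong continuity of $b\mapsto bx_l$. It uses only that $A$ lies in the centralizer.

As in [P, Lemma 3.8], we may assume that $M$ has separable predual. To see this, enlarge the given elements to a countable set that is closed under $E$ and rational $*$-algebra operations, and that contains partitions realizing (F1) for each of its members. This set generates an $E$-invariant algebra $M_0$ with separable predual. By density, (F1) holds in $M_0$ with partitions in $A\cap M_0$. So $A\cap M_0$ is a MASA in $M_0$.

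Write $A=L^\infty(\Omega,\mu)$, with $\Omega$ standard and $\mu$ given by $\varphi$. Choose refining finite Borel partitions $\mathcal P_n$ that separate points, and put $E_n=E_{\mathcal P_n}$.

Let $N$ be generated by the unitary normalizer of $A$. The modular group fixes $A$ pointwise, so it preserves $N$. By Takesaki's theorem [T] there is a $\varphi$-preserving expectation $E_N$. We use the standard fact that $N$ contains every $b$ with $bAb^*\subset A$ and $b^*Ab\subset A$.

The next lemma is a form of Popa's intertwining argument for MASAs.

**Lemma 4.1.** *Put $h_n(x)=\max_{e\in\mathcal P_n}E(x^*ex)\in A$. If $E_N(x)=0$, then $h_n(x)$ decreases to 0.*

*Proof.* For any $x\in M$, disintegrate $E(x^*ax)(s)=\int a\,d\nu_s$. Then $h_n(x)(s)$ decreases to the largest mass $h(x)(s)$ of an atom of $\nu_s$.

Suppose $h(x)\ne0$. On $\{h(x)>0\}$ choose measurably an atom $\alpha(s)$ of that mass. Let $b$ be a weak cluster point of the bounded sequence $\sum_{e\in\mathcal P_n}e\,x\,1_{\alpha^{-1}(e)}$. Then $b$ lies in the weakly closed $A$-bimodule generated by $x$. It is nonzero, since $E(x^*b)=h(x)$. For every cell $e$ we have
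$$eb=b\,1_{\alpha^{-1}(e)}.\tag{4.1}$$
So $bAb^*$ commutes with all cells, and hence $bAb^*\subset A$.

Next, $h(b^*)\ne0$. Otherwise
$$bE_n(b^*b)b^*=\sum_{e\in\mathcal P_n}(beb^*)^2\le\|b\|^2h_n(b^*)\to0 .$$
This would give $bE(b^*b)b^*=0$, hence $E(b^*b)^2=0$ and $b=0$.

Repeat the construction with $b^*$ in place of $x$. We get $b'\ne0$ in the closed bimodule generated by $b^*$, with $b'Ab'^*\subset A$. Its adjoint inherits (4.1), so also $b'^*Ab'\subset A$. Thus $b'\in N$. But $E_N(x)=0$ would force $E_N(b')=0$. ∎

### The Bernoulli extension

Choose a countable group $\Gamma$ of normalizing unitaries that generates $N$ together with $A$. It acts nonsingularly on $\Omega$. By Feldman and Moore [FM], $N$ is the von Neumann algebra of the orbit relation, twisted by a 2-cocycle.

Concretely, $y\in N$ acts on $\int^\oplus\ell^2(\Gamma s)\,d\mu(s)$ as a field of operators $y_s$, with these properties:

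- $A$ acts diagonally, and the diagonal of $y_s$ is $E(y)|_{\Gamma s}$;
- $g\in\Gamma$ sends $\delta_v$ to a unimodular multiple of $\delta_{gv}$;
- changing $s$ within its orbit conjugates $y_s$ by a diagonal unitary, so principal minors do not depend on the base point.

Let $\widetilde\Omega=\{(s,\chi):\chi\in\mathbb T^{\Gamma s}\}$, where $s$ has law $\mu$ and the labels $\chi(v)$ are independent and uniform. Let $\Gamma$ act on the first coordinate, and pull back the cocycle. The resulting algebra $\widetilde N\supset N$ is generated by $\widetilde A=L^\infty(\widetilde\Omega)$ and $\Gamma$. Integrating out $\chi$ gives a faithful normal expectation $E_N:\widetilde N\to N$.

Form the amalgamated free product $\mathcal M=M*_N\widetilde N$ (see [U]), with the faithful normal state $\psi=\varphi\circ E_N$. The centralizer of $\psi$ contains $\widetilde A$.

Call $F$ *cylindrical* if $F(s,\chi)$ is a bounded Borel function of $s$ and finitely many labels $\chi(g^{-1}s)$. Let $u_n=\sum_{e\in\mathcal P_n}\chi_e\,e$, with independent uniform $\chi_e\in\mathbb T$. Define the random element $F^{(n)}\in A$ by
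$$F^{(n)}(s)=F(s,u_n|_{\Gamma s}).$$
The map $F\mapsto F^{(n)}$ is a $\Gamma$-equivariant $*$-homomorphism on cylindrical functions. Since the $\mathcal P_n$ separate points, $\mathbb E\|F^{(n)}\|_\varphi^2\to\|F\|_\psi^2$.

The following is a random, relative version of Popa's freeness theorem for singular MASAs [P, Theorem 4.1].

**Proposition 4.2.** *For $x_0,\dots,x_m\in M$ and cylindrical $F_1,\dots,F_m$,*
$$\mathbb E\,\varphi(x_0F_1^{(n)}x_1\cdots F_m^{(n)}x_m)\longrightarrow\psi(x_0F_1x_1\cdots F_mx_m).$$

*Proof.* We use induction on $m$. By (F2), we may replace any letter by a bounded strong approximation.

Call $F=a(s)\prod_q\chi(g_q^{-1}s)^{k_q}$ a *reduced monomial* if:

- the product is nonempty and the $k_q$ are nonzero integers;
- for some $n_0$, the points $g_q^{-1}s$ lie in different cells of $\mathcal P_{n_0}$ whenever $a(s)\ne0$.

Every cylindrical function is a bounded $L^2$-limit of sums of reduced monomials and elements of $A$. To see this, approximate by trigonometric polynomials, split $\Omega$ according to the coincidences among the $g_q^{-1}s$, and discard the small set on which distinct points are not separated by $\mathcal P_{n_0}$.

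By linearity and Kaplansky's theorem, we may thus assume that each $F_l$ is in $A$ or is a reduced monomial. We may also assume that each $x_l$ with $0<l<m$ is in $A\Gamma$ or in $\ker E_N$. If some $F_l\in A$, or some such $x_l\in A\Gamma$, then merging letters lowers $m$.

In the remaining case the right side is 0 by freeness. We show that the left side tends to 0.

Each $F_l^{(n)}$ has the form $a\prod_qg_qu_n^{k_q}g_q^*$. Call its factors *legs at position $l$*. Expand each $u_n^{k_q}$ over the cells $e_q\in\mathcal P_n$. The coefficient $\mathbb E\prod\chi_{e_q}^{k_q}$ depends only on which cells coincide, and it vanishes if some cell occurs only once.

By Möbius inversion, the left side is a fixed linear combination of sums $S_\varpi$, indexed by partitions $\varpi$ of the legs without singletons. Here $S_\varpi$ is obtained by replacing $u_n^{k_q}$ with $e_q$, applying $\varphi$, and summing over all choices of cells that are constant on the blocks of $\varpi$.

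If a block contains two legs at the same position, then $S_\varpi=0$ for large $n$. Assume no block does.

Let $(V_q)$ be Haar distributed on the group of tuples of unitaries in $\operatorname{span}\mathcal P_n$ whose product over each block is 1. By orthogonality of characters, $S_\varpi$ is the expectation of $\varphi$ applied to the word with $V_q$ in place of $u_n^{k_q}$.

Choose legs $q,q'$ in a common block, at positions $l<l'$, with $l'-l$ minimal. Factors at one position commute, so the word can be written as
$$Y_1V_qYV_{q'}Y_2,\qquad Y=g_q^*x_l\cdots x_{l'-1}g_{q'}.$$
For unitary $U\in\operatorname{span}\mathcal P_n$, the substitution $(V_q,V_{q'})\mapsto(V_qU,U^*V_{q'})$ preserves the law. Averaging over $U$ replaces $Y$ by $E_n(Y)$. By (F2), it suffices to show that $\mathbb E\|E_n(Y)\|_\varphi^2\to0$.

If $l'=l+1$, then $Y$ is a fixed element of $\ker E_N$, and (F1) applies.

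Otherwise, minimality shows that the legs inside $Y$ belong to different blocks. Their unitaries are therefore independent and Haar distributed. So $Y=xVY'$, where $x\in\ker E_N$ is fixed, $Y'$ is a word as in (F2), and $V$ is Haar distributed and independent of $Y'$. For $n\ge n_1$,
$$\mathbb E\|E_n(Y)\|_\varphi^2\le\mathbb E\|E_{n_1}(Y)\|_\varphi^2=\sum_{e\in\mathcal P_{n_1}}\mathbb E\,\varphi\big(eY'^*E_n(x^*ex)Y'e\big).$$
By (F1) and (F2), as $n\to\infty$ we may replace $E_n(x^*ex)$ by $E(x^*ex)\le h_{n_1}(x)$. So the upper limit is at most $\sup_n\mathbb E\,\varphi(Y'^*h_{n_1}(x)Y')$. This tends to 0 as $n_1\to\infty$, by Lemma 4.1 and (F2). ∎

## 5. Proofs of Theorems C and A

*Proof of Theorem C.* Replace $(x_j,c,\zeta,\sigma)$ by $(x_j+\epsilon,\,c+\epsilon,\,\zeta+\epsilon,\,\sigma+2\epsilon)$ for small $\epsilon>0$. We may then assume that both inequalities in (H) hold with a positive margin. It suffices to prove the conclusion with an arbitrary $z_1>z_0$ in place of $z_0$.

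It also suffices to find the partition in $\widetilde A\subset\mathcal M$. Indeed, we can then approximate it by a cylindrical partition $p$. By Proposition 4.2 and polynomial approximation,
$$\mathbb E\sum_j\|(E_{p^{(n)}}(x_j)-z_1)_+\|_\varphi^2\longrightarrow\sum_j\|(E_p(x_j)-z_1)_+\|_\psi^2 ,$$
and some sample of $p^{(n)}$ is the required partition in $A$.

**Step 1: operators on a graph.** Put
$$S_j=E_N\big((\zeta-x_j)^{-1}\big)^{-1},\qquad y_j=\zeta-S_j .$$
Then $\|y_j\|\le c$, and $y_j\ge E_N(x_j)$ by Jensen's operator inequality. Also $E((\zeta-y_j)^{-1})=E((\zeta-x_j)^{-1})$. So the $y_j$ satisfy (H) with a margin.

By Kaplansky's theorem, approximate $y_j$ strongly by self-adjoint elements of $\operatorname{span}A\Gamma$ of norm at most $c$. These satisfy (H) outside a set of small measure. Compress them by the complement of that set. We obtain $X_j\in\operatorname{span}A\Gamma$, of norm at most $c$, that satisfy (H) and have $\|X_j-y_j\|_\varphi$ as small as we wish.

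The $X_j$ live on the bounded-degree graph that finitely many elements of $\Gamma$ define on each orbit. Take a small $\gamma\in(0,1)$ and put $g(\lambda)=1/\max(z_1-\lambda,\gamma)$. Applying Theorem 3.1 on the orbits, with labels $\chi$, gives an $r$-partition $p$ in $\widetilde A$.

**Step 2: the error terms.** Fix $i,j$, and drop the index $j$. Put
$$G=p_i\,g(p_iXp_i)\,p_i,\qquad T=\zeta-X,\qquad b=(E_N(G)-T^{-1})_+ .$$
For fixed $X$ and $\gamma$, we can make $\|b\|_\varphi$ arbitrarily small by taking $\delta$ small and then $\ell$ large in Theorem 3.1.

To see this, use polynomial approximation to find a self-adjoint $H\in N$ within $\delta$ of $E_N(G)-T^{-1}$ in norm. Its entries vanish beyond some graph distance $m$ that is independent of $\ell$. By Theorem 3.1, the compression of $H_s$ to $B_\ell(s)$ is at most $2\delta$. This compression and $H_s$ have the same moments at $\delta_s$ up to order $\ell/m$. Hence $\|(H-2\delta)_+\|_\varphi\to0$ as $\ell\to\infty$. The assertion follows from uniform norm continuity of the positive part on bounded sets.

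Put
$$T'=(T^{-1}+b)^{-1},\qquad b'=p_i\,(p_iXp_i-z_1+\gamma)_+\,p_i .$$
These have the following properties:

- $E_N(G)\le T'^{-1}$ and $0\le T'\le T$.
- $T-T'=T'bT$ is small in $\|\cdot\|_\varphi$.
- The inverse of $G$ in the corner $p_i\mathcal Mp_i$ is $p_i(z_1-X)p_i+b'$.
- $0\le b'\le(c+1)\gamma G$, so $\psi(b')\le(c+1)\gamma\big((\zeta-c)^{-1}+\|b\|_\varphi\big)$.

**Step 3: freeness.** This step is in the spirit of Lehner's norm formula for free operators [Le].

Let $f$ be the projection of $L^2(\mathcal M,\psi)$ onto the closed span of the reduced words that begin with a letter of $M\cap\ker E_N$. It commutes with $N$, and
$$(1-f)a(1-f)=E_N(a)(1-f)\quad(a\in M),\qquad faf=E_N(a)f\quad(a\in\widetilde N).$$
The first identity gives $\|(\zeta-x)^{-1/2}(1-f)S^{1/2}\|\le1$. Hence $S(1-f)\le\zeta-x$, that is,
$$x\le y+Sf .$$
The second identity gives $\|G^{1/2}fT'^{1/2}\|\le1$. Hence
$$p_iT'fp_i\le p_i(z_1-X)p_i+b' .$$
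Since $Sf\le T'f+|S-T'|$, we conclude that
$$p_ixp_i\le z_1p_i+p_i\big(y-X+|S-T'|\big)p_i+b' .$$
Note that $S-T'=(X-y)+(T-T')$.

Sum over $i$, and put $H_j=E_p(x_j)-z_1$. We get $H_j\le e_j$, where the norm of $e_j$ is bounded independently of our choices. Moreover $\|e_j\|_\psi$ can be made arbitrarily small for all $j$: first choose the $X_j$ and $\gamma$, then $\delta$, then $\ell$.

Finally,
$$\psi\big((H_j)_+^3\big)\le\psi\big((H_j)_+\,e_j\,(H_j)_+\big).$$
Uniformly in $p$, the element $(H_j)_+$ is a norm limit of fixed polynomials in $x_j,p_1,\dots,p_r$. So (F2), applied to $\widetilde A\subset\mathcal M$, shows that the right side tends to 0 with $\|e_j\|_\psi$. Hence $\|(H_j)_+\|_\psi$ can be made arbitrarily small. ∎

*Proof of Theorem A.* The case $kr=1$ is trivial. Lift $x_j$ to self-adjoint contractions $x_{j,n}$. Choose $\gamma_n\to0$ along the ultrafilter so slowly that the projections
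$$q_n=1_{\{\max_j|E(x_{j,n})|\le\gamma_n\}}$$
have trace tending to 1. Replacing $x_{j,n}$ by $q_n(x_{j,n}-E(x_{j,n}))q_n/(1+\gamma_n)$, we may assume $E(x_{j,n})=0$.

For $|\lambda|\le1<\zeta$ we have $(\zeta-\lambda)^{-1}\le(\zeta+\lambda)/(\zeta^2-1)$. So (H) holds with $\sigma=1/\zeta$. Take $\zeta=\sqrt{kr}$, which gives $z_0=2\sqrt{k/r}$.

Theorem C gives partitions $p_n$ with $\|(E_{p_n}(x_{j,n})-z_0)_+\|_2<1/n$. Their ultraproduct is the required partition. The two-sided bound follows by taking the pair $x,-x$.

A state $\Phi$ that extends a pure state of $\mathbf A$ has $\mathbf A$ in its multiplicative domain. So $\Phi\circ E_p=\Phi$ for all $p$, and paving forces $\Phi=\Phi\circ E_{\mathbf A}$. This is the argument of [KS]. ∎

## 6. Proof of Theorem B

Assume $\|x\|=1$. Call a normal positive functional $\phi$ *$A$-central* if $\phi(ay)=\phi(ya)$ for all $a\in A$ and $y\in M$. The supports of such functionals commute with $A$, so they lie in $A$. They form an upward directed family. Let $e_0$ be its supremum.

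We treat the corners cut out by $e_0$ and $1-e_0$ separately, and then take the union of the two partitions.

### The corner $e_0$

Let $e$ be the support of an $A$-central state. Theorem C applies to $Ae\subset eMe$. Put $a=E(exe)$ and $y=exe-a$. Then $\|y\|\le2$, $E(y)=0$ and $E(y^2)\le1$. The identity
$$\frac1{\zeta-\lambda}=\frac1\zeta+\frac\lambda{\zeta^2}+\frac{\lambda^2}{\zeta^2(\zeta-\lambda)}$$
shows that $y$ and $-y$ satisfy (H) with $\zeta=2+\sqrt{2r}$ and $\sigma=1/(\zeta-2)$. Then $z_0=(1+\sqrt{2/r})^2-1$. This is less than $\varepsilon$ for
$$r=\lfloor8\varepsilon^{-2}+4\varepsilon^{-1}\rfloor+1,$$
because $(\sqrt{1+\varepsilon}+1)^2\le4+2\varepsilon$.

By Theorem C there are $r$-partitions $p$ of $e$ for which
$$b=(E_p(y)-z_0)_+-(-E_p(y)-z_0)_+$$
tends strongly to 0.

For so-paving, let $q\le e$ be the spectral projection of $E_p(y)$ for $[-\varepsilon,\varepsilon]$. It tends strongly to $e$.

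For app-paving, put $x'=exe-b$. Then $\|x'\|\le3$ and $\|E_p(x')-a\|\le z_0$.

Finally add $e_0-e$ to $p_1$, and let $e$ increase to $e_0$.

### The corner $1-e_0$

Here we may assume that $M$ has no nonzero $A$-central normal positive functional. Put $r=\lfloor\varepsilon^{-1}\rfloor+1$.

Fix a normal state $\phi$ with support $s$. Let $\xi$ be its vector in the positive cone of the standard form [T]. Define
$$[y]^2=\langle y\xi,\xi y\rangle=\|\Delta^{1/4}sys\,\xi\|^2,$$
where $\Delta$ is the modular operator of $\phi$ on $sMs$. This is a Hilbert seminorm, and $[y^*]=[y]$.

**Lemma 6.1.** *If $y_1,\dots,y_m$ are self-adjoint and $\sum_l[y_l]^2<\gamma^3$, then there is a projection $q$ with $\phi(1-q)\le\gamma$ and $\|qy_lq\|\le2\gamma$ for all $l$.*

*Proof.* We may work in $sMs$. Let $\mathsf S$ be the Tomita operator. For self-adjoint $y$, the vector $\eta=(1+\Delta^{-1/2})^{-1}y\xi$ lies in the domain of $\mathsf S$. It satisfies $\eta+\mathsf S\eta=y\xi$ and $\|\eta\|\le[y]/2$.

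Approximate $\eta$ in the graph norm of $\mathsf S$ by $b_0\xi$ with $b_0\in sMs$, and put $b=b_0+(y-b_0-b_0^*)/2$. Then $y=b+b^*$, and $\|b\xi\|$ is arbitrarily close to $\|\eta\|$.

So we can write $y_l=b_l+b_l^*$ with $\sum_l\phi(b_l^*b_l)<\gamma^3$. Take $q=1_{[0,\gamma^2]}(\sum_l b_l^*b_l)$. ∎

For a partition $\mathcal P$ put $\xi_{\mathcal P}=\sum_{e\in\mathcal P}e\xi e$. Under refinement these vectors converge to a vector that commutes with $A$. Its vector functional is $A$-central, so the limit is 0. Fix $\mathcal P$ with $\|\xi_{\mathcal P}\|$ small.

Let $a$ be a weak cluster point of $E_{\mathcal Q}(x)$ as $\mathcal Q$ is refined. It is a self-adjoint contraction in $A$. By Mazur's theorem there is a convex combination $\bar x=\sum_lt_lE_{\mathcal Q_l}(x)$, with each $\mathcal Q_l$ refining $\mathcal P$, such that $\|(\bar x-a)\xi\|$ is small. Then $[\bar x-a]$ is small too.

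Build a random $r$-partition $p$ as follows. Independently for each $e\in\mathcal P$, choose $l$ with probability $t_l$, and colour the cells of $\mathcal Q_l$ under $e$ independently and uniformly. Then
$$\mathbb E\,E_p(x)=\tfrac1rx+(1-\tfrac1r)\bar x,\qquad\mathbb E\,p_i=\tfrac1r .$$

Let $Y$ be $E_p(x)$ or one of the $p_i$. Then $(1-e)Y(1-e)$ does not depend on the choices made under $e$. Moreover
$$\sum_e[Ye]^2=\sum_e[eY]^2=\langle Y\xi Y,\xi_{\mathcal P}\rangle\le\|\xi_{\mathcal P}\|,\qquad\sum_e[eYe]^2\le\|\xi_{\mathcal P}\|^2 .$$
The Efron–Stein inequality therefore gives
$$\mathbb E\big([Y-\mathbb EY]^2\big)\le\sum_e\mathbb E\big([eY+Ye-eYe]^2\big)\le9\|\xi_{\mathcal P}\| .$$

Given $\gamma>0$, we can thus choose a sample $p$ and apply Lemma 6.1. This yields a projection $q$ with $\phi(1-q)\le\gamma$ and
$$\big\|q\big(E_p(x)-(1-\tfrac1r)a\big)q\big\|\le\tfrac1r+2\gamma,\qquad\|qp_iq\|\le\tfrac1r+2\gamma .$$
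Since $1/r<\varepsilon$ and $\phi,\gamma$ are arbitrary, the first inequality gives so-paving. The second shows that $x'=qxq$ satisfies $\|E_p(x')\|\le\frac1r+2\gamma$, and these $x'$ approximate $x$ strongly.

### Combining the corners

The union of the two partitions has size $n\le8\varepsilon^{-2}+5\varepsilon^{-1}+2$. The map $E_p$ kills the off-diagonal corners of $x$. Adding the two projections $q$, and the two elements of $A$, proves so-pavability.

For app-pavability, add the off-diagonal corners of $x$ to the two approximants. We get elements $x'\to x$ strongly with $\|x'\|\le4$. They satisfy $\|E_p(x')-a'\|\le\varepsilon'$ for contractions $a'\in A$ and a fixed $\varepsilon'<\varepsilon$. Since $\liminf\|x'\|\ge1$, replacing $a'$ by $\min(1,\|x'\|)\,a'$ shows that $x'$ is eventually $(\varepsilon,n)$ pavable. ∎
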